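\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title[A first order barrier for fully nonlinear equations]{Two-scale Oscillations and a First Order Barrier for Fully Nonlinear Elliptic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that solutions of uniformly elliptic equations $F(D^2u)=0$ have no Sobolev regularity above order one that is independent of the ellipticity ratio. For every $d\ge50$ and $s>0$ we construct a smooth uniformly elliptic $F$ and a viscosity solution in the unit ball of $\R^d$, with smooth boundary values, which does not belong to $W^{1+s,1}_{\rm loc}$. Every piecewise polynomial $v_N$ of fixed degree on $N$ convex cells satisfies
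\[
\|u-v_N\|_{L^1}\ge c\,N^{-(1+s)/d}.
\]
Hence no finite element method has an order greater than one on this class of equations, even with high degree and adaptive, anisotropic meshes. The solution is obtained by iterating a two-scale oscillation. Each iteration reduces the length scale by an arbitrarily large factor, while the volume and the oscillation of the gradient decrease only by fixed factors.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper concerns viscosity solutions of the fully nonlinear equation
\begin{equation}\label{pde}
F(D^2u)=0\qquad\text{in the unit ball } B_1\subset\R^d .
\end{equation}
Here $F$ is a Lipschitz function on the space $\Sy^d$ of symmetric matrices, and it is uniformly elliptic: for some $0<\lambda\le\Lambda$,
\begin{equation}\label{ell}
\lambda I\le DF(M)\le\Lambda I\qquad\text{for a.e. }M\in\Sy^d .
\end{equation}
Continuous boundary values determine a unique solution \cite{CC}. Equation \eqref{pde} is the general Isaacs equation with constant coefficients, and its linearizations are equations $A(x):D^2w=0$ in non-divergence form.

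The following is known about the smoothness of $u$.
\begin{itemize}
\item \emph{Classical solutions.} If $d=2$ \cite{Nirenberg}, or if $F$ is convex or concave (Evans--Krylov, see \cite{CC}), then $u\in C^{2,\alpha}_{\rm loc}$.
\item \emph{H\"older continuous gradients.} In general $u\in C^{1,\alpha}_{\rm loc}$ with $\alpha=\alpha(d,\Lambda/\lambda)>0$ \cite{CC}. The fractional Sobolev estimates of E.~Pimentel, M.~Santos and E.~Teixeira \cite{PST} also have an exponent that depends on the ellipticity.
\item \emph{Partial regularity.} A small power of $|D^2u|$ is integrable, by work of F.-H.~Lin \cite{Lin}. If $DF$ is uniformly continuous, S.~Armstrong, L.~Silvestre and C.~Smart \cite{ASS} proved that $u$ is classical off a closed set of dimension less than $d$.
\item \emph{Singular solutions.} N.~Nadirashvili and S.~Vl\u{a}du\c{t} found the first non-classical solution \cite{NV07}. They later showed that $\alpha$ can be arbitrarily small for $d\ge5$ \cite{NV13}; see also \cite{NTV}. S.~Kim \cite{Kim} has constructed singular solutions for $d=4$. B.~Chu \cite{Chu} has constructed $C^{1,1}$ solutions, for Lipschitz $F$, whose singular sets have positive measure.
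\end{itemize}

Numerical analysis follows the same division. Monotone, stable and consistent schemes converge \cite{BS}. For nonconvex $F$ they do so at a small algebraic rate, as L.~Caffarelli and P.~Souganidis \cite{CS} and N.~Krylov \cite{Krylov} proved. R.~Nochetto and W.~Zhang \cite{NZ} introduced a monotone two-scale finite element method for linear equations. They proved rates of at most first order, assuming that the solution is at least piecewise $C^{2,\alpha}$. A.~Salgado and W.~Zhang \cite{SZ} extended the method to Isaacs equations. High order and adaptive methods are available under the Cordes condition, which gives $H^2$ regularity \cite{SS,KS}.

It is natural to hope that adaptivity and high order can also overcome the lack of classical regularity in general. The examples above do not contradict this hope. They all belong to $W^{2,4}_{\rm loc}$, and those with a small H\"older exponent have a point singularity, which mesh grading resolves. The speed of adaptive approximation is governed by smoothness in $L^p$ for small $p$, and not by H\"older exponents \cite{DeVore}. Moreover, minimizers of uniformly convex integrals with bounded Hessian are in $H^2_{\rm loc}$ whatever the ellipticity ratio. The question is thus whether \eqref{pde} has some analogue of this fact:
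\begin{center}
\emph{is there $s=s(d)>0$ such that all solutions of all equations \eqref{pde} are in $W^{1+s,1}_{\rm loc}$?}
\end{center}
Our main result is that the answer is no. Let $\Delta_{he}^l$ be the $l$-th forward difference with step $he$.

\begin{theorem}[no smoothness above order one]\label{T:main}
Let $d\ge50$ and $0<\sigma<1$. There exist a uniformly elliptic $F\in C^\infty(\Sy^d)$, with bounded derivatives of every positive order, and a viscosity solution $u\in C^1(\overline B_1)$ of \eqref{pde}, smooth outside a compact null subset of $B_1$, with the following property. For every even $l\ge4$ there are $c,h_0>0$ and sets $E_h\subset B_{1/2}$, $0<h\le h_0$, such that
\begin{equation}\label{rough}
|E_h|\ge c\,h^\sigma,\qquad \Delta^l_{he}u(x)\ge c\,h^{1+\sigma}\quad\text{for all }x\in E_h,\ |e|=1 .
\end{equation}
In particular $u\notin W^{1+s,1}_{\rm loc}(B_1)$ for $s>2\sigma$. More generally, $u$ is not locally in the Besov space $B^{1+s}_{p,\infty}$ if $0<p\le\infty$ and $s>\sigma(1+1/p)$.
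\end{theorem}

The same solution limits every finite element method.

\begin{theorem}[first order barrier]\label{T:barrier}
Let $d\ge50$ and $s>0$, and let $u$ be given by Theorem \ref{T:main} with $3\sigma/(1-\sigma)\le s$. For every degree $k$ there is $c>0$ such that the following holds. Let $T_1,\dots,T_N\subset B_1$ be disjoint open convex sets which cover $B_{1/2}$ up to a null set, and let $v_N$ be a polynomial of degree at most $k$ on each $T_i$. Then
\[
\sum_i\|u-v_N\|_{L^1(T_i)}\ge c\,N^{-(1+s)/d},\qquad
\sum_i\|\nabla(u-v_N)\|_{L^1(T_i)}\ge c\,N^{-s/d}.
\]
\end{theorem}

No conformity or shape regularity is assumed, and the cells may be chosen with full knowledge of $u$. Conversely, piecewise constants on a uniform grid approximate every solution of \eqref{pde} in $B_{1/2}$ with error $O(N^{-1/d})$. The best order of approximation valid for the whole class is therefore exactly one. The operators $F$ are nonconvex, and $\Lambda/\lambda$ necessarily grows as $s\to0$. We have not optimized the dimension, and we make no claim for $3\le d<50$.

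To describe the proof, we recall an observation of \cite{NV07}: a function solves some equation \eqref{pde} if the differences $D^2u(x)-D^2u(x')$ are uniformly indefinite. We start from such a function and add an oscillation of period $\delta$ and amplitude proportional to $\delta$. The sum contains about $\delta^{-d}$ copies of the original function, of size proportional to $\delta$, and we iterate. The constants of proportionality do not depend on $\delta$, so $\sigma=O(1/|\ln\delta|)$.

Iterated oscillations are the basic tool of convex integration \cite{Nash,MS}. The closest earlier result is due to N.~Le, Q.~Sun and H.~Tran \cite{LST}, who constructed a solution of a \emph{linear} equation in $\R^3$ with measurable coefficients and unbounded variation. Like them, we use that a matrix with an indefinite diagonal block is indefinite. Harmonic cubics serve as a background in \cite{Chu} as well. In the linear problem each Hessian is tested alone, whereas here every \emph{pair} of Hessians must be tested. This requires three further ingredients.
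\begin{itemize}
\item \emph{Labels and flags.} A label is a diagonal block of the Hessian which is close to an injective, trace-free linear function of the position. It makes the difference of the Hessians at two nearby points indefinite. A flag is a large indefinite block, which does the same for distant points.
\item \emph{A transition without labels.} A block cannot carry a label where the function oscillates in the variables of that block, yet we need oscillations of full size in all variables. We let two groups of oscillations overlap only on a closed shell. There they satisfy a common degenerate elliptic equation (Lemma \ref{L:shell}).
\item \emph{A parameter that separates the copies.} Different copies carry different quadratic terms. All estimates are proved for the resulting family of functions.
\end{itemize}

The paper is organized as follows. Section \ref{S:operator} constructs $F$ from a set of Hessians. Section \ref{S:profile} defines the oscillating profile, and Section \ref{S:cell} proves the estimates for pairs of Hessians. Section \ref{S:rates} carries out the iteration and proves both theorems.

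\section{From Hessians to elliptic operators}\label{S:operator}

For $M\in\Sy^d$ let $|M|$ be the Frobenius norm, let $M[e]=Me\cdot e$, and let $M_V$ be the diagonal block of $M$ on a coordinate subspace $V$. When convenient we extend $M_V$ by zero. We measure indefiniteness by
\[
\iota(M):=\min\{\lambda_{\max}(M),\,-\lambda_{\min}(M)\},
\]
and we use without comment that
\[
\iota(aM)=|a|\,\iota(M),\qquad \iota(M)\ge\iota(M_V),\qquad \iota(M+M')\ge\iota(M)-|M'|.
\]
On the space $\Sy_0^k$ of trace-free matrices, $\iota(M)\ge c(k)|M|$.

The next result is a version, with discrete scaling, of the extension argument in \cite{NV07}; see also \cite{Chu,Kim}.

\begin{proposition}[construction of $F$]\label{P:operator}
Let $0<\mu<1$, let $S\subset\Sy^d\setminus\{0\}$ be compact, and set $\Sigma=\bigcup_{k\in\mathbb Z}\mu^kS$. Assume that
\begin{enumerate}
\item[(i)] $\iota(M-M')\ge c\,|M-M'|$ for some $c>0$ and all $M,M'\in\Sigma$;
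\item[(ii)] near each $M_0\in\Sigma$, the set $\Sigma$ lies in a smooth submanifold whose nonzero tangent vectors at $M_0$ have $\iota>0$.
\end{enumerate}
Then there is a uniformly elliptic $F\in C^\infty(\Sy^d)$, with bounded derivatives of every positive order, which vanishes on $\Sigma_+=\bigcup_{k\ge0}\mu^{-k}S$.
\end{proposition}

\begin{proof}
We say that $\psi$ has degree $j$ if $\psi(\mu M)=\mu^j\psi(M)$. The quotient of $\Sy^d\setminus\{0\}$ by $M\mapsto\mu M$ is a compact manifold, so finite partitions of unity of degree $0$ are available. Put $\theta(M)=\dist(M,\Sigma)/|M|$.

\smallskip
\textbf{Step 1.} The tangent space in (ii) contains no nonzero positive semidefinite matrix. By separation, it is orthogonal to some positive definite matrix. Hence near $M_0$ there is a smooth function which vanishes on $\Sigma$ and has a positive definite gradient. We extend these functions with degree $1$ and glue finitely many of them by a partition of unity of degree $0$. The result $F_1$ vanishes on $\Sigma$, and there its gradient is a convex combination of the local gradients. Thus $F_1$ is smooth and satisfies \eqref{ell} on $\{\theta<\eta\}$, for some $\eta,\lambda,\Lambda>0$.

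\smallskip
\textbf{Step 2.} Let $\mathcal P(M)=\max\{A:M\,:\,\lambda I\le A\le\Lambda I\}$. After increasing $\Lambda$, assumption (i) gives $\mathcal P(M-M')\ge0$ for $M,M'\in\Sigma$. Therefore
\[
F_2(M):=\inf_{M'\in\Sigma}\mathcal P(M-M')
\]
vanishes on $\Sigma$. Since $\mathcal P$ is subadditive, $F_2$ is finite and $F_2(M)-F_2(M')\le\mathcal P(M-M')$ everywhere. Hence $F_2$ satisfies \eqref{ell}.

We have $|F_1-F_2|\le C\theta|M|$ on $\{\theta\le\eta/4\}$, and $|D\theta|\le2/|M|$. Take a logarithmic cutoff $0\le\chi\le1$ which equals $1$ near $0$, vanishes on $[\eta/4,\infty)$, and has $\sup\theta|\chi'(\theta)|$ small. Then
\[
F_3:=\chi(\theta)F_1+(1-\chi(\theta))F_2
\]
is uniformly elliptic, has degree $1$, and equals $F_1$ on some set $\{\theta<\theta_0\}$.

\smallskip
\textbf{Step 3.} Choose $0\le\psi\in C_c^\infty(\Sy^d\setminus(\Sigma\cup\{0\}))$ with $\sum_k\psi(\mu^k\cdot)\le1$, and with equality where $\theta\ge\theta_0/2$. Let $\tilde F_3$ be a mollification of $F_3$, let $\Phi=\psi\,(\tilde F_3-F_3)$, and set
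\[
F_4:=F_3+\sum_{k\in\mathbb Z}\mu^{-k}\Phi(\mu^k\cdot).
\]
This function has degree $1$, is smooth away from $0$, and vanishes on $\Sigma$. Its gradient differs from an average of gradients of $F_3$ by $O(\|\tilde F_3-F_3\|_\infty)$. So $F_4$ is uniformly elliptic if the mollification is fine enough. Finally, we blend $F_4$ with its own mollification in the same way, in a ball about $0$ which misses $\Sigma_+$. The derivative bounds follow by scaling.
\end{proof}

\section{The two-scale profile}\label{S:profile}

\subsection{Blocks and labels}
Since $d\ge50$, we can write $d=2+m+2n$ with $16\le n\le m\le n+2$. We split $\xi\in\R^d$ as
\[
\xi=(z,y),\qquad z=(z_1,z_2,w)\in\R^2\times\R^m,\qquad y=(y^+,y^-)\in\R^n\times\R^n .
\]
The corresponding coordinate subspaces are $Z$, $W$, $Y$, $Y^\pm$. The components of $y^+$ and $y^-$ are the $y_j$ with $j\in I^+=\{1,\dots,n\}$ and $j\in I^-=\{n+1,\dots,2n\}$. The unit vector in direction $y_j$ is $\be_j$.

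\begin{lemma}[labels]\label{L:labels}
There are harmonic cubic forms $q$ on $\R^m$ and $q'$ on $\R^n$, linear maps $B$ and $B'$ with values in $\Sy^m_0$ and $\Sy^n_0$, and matrices $B_j\in\Sy_0^m+i\Sy_0^m$, such that
\begin{align*}
\cL(z,x,v)&:=D^2q(w)+B(z_1,z_2,x)+\re\sum_{j=1}^{2n}v_jB_j,\\
\cL'(y,z,x)&:=D^2q'(y^+)+B'(y^-,z,x)
\end{align*}
satisfy, for all $z,y$, all $x\in\R^d$ and all $v\in\mathbb C^{2n}$,
\begin{equation}\label{labels}
\iota(\cL(z,x,v))\ge|z|+|x|+|v|,\qquad \iota(\cL'(y,z,x))\ge2(|y|+|z|+|x|).
\end{equation}
Moreover, $B'(0,0,x)$ has zero diagonal.
\end{lemma}

\begin{proof}
The Hessian of the harmonic cubic $\sum_{j<m}\re(w_j+iw_{j+1})^3$ has the entries $6w_1$ and $-6w_{j+1}$. It is thus an injective linear function of $w$. The same holds with $n$ in place of $m$.

We extend these maps to injective linear maps $\cL$ and $\cL'$. This is possible because their domains have real dimensions
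\[
2m+4+6n\le8m+4\le\dim\Sy_0^m,\qquad 2d\le6n+8\le\dim\Sy_0^n .
\]
Since $d+n\le n(n-1)/2$, we can take $B'(0,0,x)$ with zero diagonal. Multiplying everything by a large constant gives \eqref{labels}.
\end{proof}

\subsection{Construction of the profile}
The profile $\Psi=\Psi_1+\dots+\Psi_5$ is a smooth function of a slow variable $x$ and a periodic fast variable $\xi$:
\[
p=(x,\xi)\in\mathcal X:=\R^d\times(\R/2\pi\mathbb Z)^d,\qquad \zeta:=(x,z).
\]
Quantities such as $|p|$, $|p-p'|$ and $|\zeta-\zeta'|$ refer to the flat metric. The norm $\|\cdot\|_{C^1}$ is the sum of the supremum and the Lipschitz constant. We shall choose radii $r_1=1/4$ and $r_{k+1}\le r_k/2$, and we set
\[
\cO_k=\{|\zeta|<r_k\}\quad(k=1,2,3),\qquad \cO_k=\{|p|<r_k\}\quad(k=4,5).
\]
For $k\ge2$ the term $\Psi_k$ will have compact support in $\cO_{k-1}$.

We use three times a \emph{thin cutoff}. Let $h(a,b)$ be a polynomial in two groups of variables which vanishes to second order on $\{a=0\}$. Let $\chi,\tilde\chi$ be fixed cutoff functions equal to $1$ near $0$. Then $h_\eta=\chi(a/\eta)\tilde\chi(b)h$ equals $h$ near the origin, and
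\begin{equation}\label{thin}
\|D_b^2h_\eta\|_{C^1}=O(\eta)\qquad\text{as }\eta\to0 .
\end{equation}

\smallskip
\emph{The label in $W$.} Let $\Psi_1=\Psi_1(\zeta)$ have compact support in $\{|\zeta|<1/2\}$, with
\[
\Psi_1=q(w)+\tfrac12B(z_1,z_2,x)[w]\quad\text{in }\cO_1 .
\]
Then $D_w^2\Psi_1=\cL(z,x,0)$ in $\cO_1$.

\smallskip
\emph{The flag in $Z$.} Let $a_2=2\|D_\xi^2\Psi_1\|_\infty+3$. By \eqref{thin} with $a=(z_1,z_2)$, we can choose $\Psi_2=\Psi_2(\zeta)$ and $r_2$ so that
\begin{equation}\label{Psi2}
\Psi_2=a_2z_1z_2\quad\text{in }\cO_2,\qquad \|D_w^2\Psi_2\|_{C^1}\le\tfrac1{100}.
\end{equation}
Write $H^0=D_\xi^2(\Psi_1+\Psi_2)$. We fix $0<\kappa<1$ such that, for all $\zeta,\zeta',\tau$,
\begin{equation}\label{kappa}
|H^0(\zeta)-H^0(\zeta')|+|\cL(0,\tau,0)|\le\frac1{24\kappa}\max\{|\zeta-\zeta'|,|\tau|\}.
\end{equation}

\smallskip
\emph{The oscillations in $Y$.} With $r_*=r_2/10$, define
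\[
g(z)=8\Big(\frac{(z_1+r_*)^2+z_2^2}{r_*^2}+\frac{|w|^4}{r_*^4}-1\Big),\qquad \ell^\pm=1\pm g .
\]
The shell $\{|g|\le4\}$ is compact, lies in $\{|z|\le r_2/4\}$, and contains no critical point of $g$. Let $f\in C^\infty(\R)$ be supported in $[0,5]$, with $f(\ell)=e^{L-L/\ell}$ for $0<\ell\le4$. The constant $L$ is fixed in the next lemma. Let $\chi_3\in C_c^\infty(B_{r_2/2})$ equal $1$ near $0$. For $j\in I^\pm$ set
\[
\alpha_j(\zeta)=\chi_3(x)\,f(\ell^\pm(z))\,e^{B_j[w]/2},\qquad H_j(\zeta)=e^{-iy_j}D_\xi^2\big(\alpha_je^{iy_j}\big).
\]
The two groups $I^\pm$ are both present only where $|g|<1$. Since $f$ is flat at $0$,
\begin{equation}\label{flat}
|D^k\alpha_j|\le C\max\{\ell^\pm,0\}^8\qquad\text{for }k\le3,\ j\in I^\pm .
\end{equation}

\begin{lemma}[equation on the shell]\label{L:shell}
There are constants $L,k_0,C$ with the following property. Let $|g(z)|\le2$, and let $e\in Z$ satisfy $|e|\le2$ and $|e\cdot\nabla g(z)|\ge\kappa|\nabla g(z)|$. If $j\in I^\pm$ and $\ell:=\ell^\pm(z)>0$, then there are real numbers $b_j,k_j$ such that
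\[
H_j(\zeta)[e+b_j\be_j]+k_jH_j(\zeta)[\be_j]=0,\qquad 2nb_j^2+1\le k_0\le k_j\le C\ell^{-4}.
\]
\end{lemma}

\begin{proof}
Near $z$ we have $\alpha_j=\chi_3(x)e^{\phi}$ with $\phi=L-L/\ell^\pm+B_j[w]/2$. Write $\partial_e\phi=\beta+i\beta'$ and $\partial_e^2\phi=\gamma+i\gamma'$. Since $\ell\le3$, there are $c_1,C_1>0$, independent of $L\ge1$, such that
\[
c_1L\ell^{-2}-C_1\le|\beta|\le C_1L\ell^{-2},\qquad |\gamma|\le C_1L\ell^{-3},\qquad|\beta'|+|\gamma'|\le C_1 .
\]
The left-hand side of the required identity equals
\[
\alpha_j\big(\gamma+i\gamma'+(\beta+i\beta'+ib_j)^2-k_j\big).
\]
It vanishes for $b_j=-\beta'-\gamma'/(2\beta)$ and $k_j=\gamma+\beta^2-\gamma'^2/(4\beta^2)$. Set $k_0=2nC_1^2+1$. For large $L$ we have $|\beta|\ge1$, $|b_j|\le C_1$ and $k_0\le k_j\le C\ell^{-4}$.
\end{proof}

Since $g(0,0,w)=8|w|^4/r_*^4$ and $f(1)=1$, we have $D_w^2\alpha_j(0)=B_j$. We choose $r_3$ so small that $\chi_3=1$ on $B_{2r_3}$ and
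\begin{align}
\Big|\re\sum_jv_j\big(D_w^2\alpha_j(\zeta)-B_j\big)\Big|&\le\tfrac14|v| &&\text{if }|\zeta|\le2r_3,\label{r3a}\\
|g(z)-g(z')|&<1&&\text{if }|z|,|z'|\le1,\ |z-z'|\le r_3.\label{r3b}
\end{align}
We then define
\[
\Psi_3=\epsilon\,\re\sum_{j=1}^{2n}\alpha_j(\zeta)e^{iy_j},
\]
where $0<\epsilon<1$ is so small that
\begin{equation}\label{eps}
\|D_\xi^2\Psi_3\|_{C^1}\le\tfrac{r_3}{100},\qquad C_*\epsilon\le\tfrac14 .
\end{equation}
The constant $C_*$ appears in \eqref{AE} below. It depends only on the objects chosen before $\epsilon$.

\smallskip
\emph{The labels in $Y^\pm$.} By \eqref{thin} with $a=y$, we choose $\Psi_4$ and $r_4$ so that
\begin{equation}\label{Psi4}
\Psi_4=\sum_\pm\Big(q'(y^\pm)+\tfrac12B'(y^\mp,z,x)[y^\pm]\Big)\quad\text{in }\cO_4,\qquad \|D_z^2\Psi_4\|_{C^1}\le\tfrac{\epsilon r_3}{100}.
\end{equation}

\smallskip
\emph{The flag in $Y$.} Let $a_5=2\|D_\xi^2(\Psi_1+\dots+\Psi_4)\|_\infty+2$. By \eqref{thin} with $a=y^-$, we choose $\Psi_5$ and $r_5$ so that
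\begin{equation}\label{Psi5}
\Psi_5=a_5y_{n+1}y_{n+2}\quad\text{in }\cO_5,\qquad\|D^2_{(z,y^+)}\Psi_5\|_{C^1}\le\tfrac{\epsilon r_3}{100}.
\end{equation}

\subsection{Properties of the profile}
Let $H=D_\xi^2\Psi$. For $\tau\in\R^d$, let $Q(\tau)\in\Sy^d$ be the block diagonal matrix whose only nonzero blocks are
\[
Q(\tau)_W=\cL(0,\tau,0),\qquad Q(\tau)_{Y^+}=Q(\tau)_{Y^-}=B'(0,0,\tau).
\]
The block $Q(\tau)_Y$ has zero diagonal, and $|Q(\tau)_Y|\ge|\tau|$. The explicit formulas for $\Psi_1,\dots,\Psi_5$ give
\begin{equation}\label{affine}
\Psi(x,\xi)=\Psi(0,\xi)+\tfrac12Q(x)[\xi]\qquad\text{in }\cO_5 .
\end{equation}

\begin{lemma}[flags and labels of $\Psi$]\label{L:profile}
\hfill
\begin{enumerate}
\item[(a)] If $p\in\cO_2$ and $p'\notin\cO_1$, then $\iota(H(p)-H(p'))\ge2$. In particular $\iota(H(p))\ge2$.
\item[(b)] If $p\in\cO_5$ and $p'\notin\cO_4$, then $\iota(H(p)_Y-H(p')_Y)\ge2$. In particular $\iota(H(p)_Y)\ge2$.
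\item[(c)] If $p,p'\in\cO_4$, then $\iota(H(p)_{Y^+}-H(p')_{Y^+})\ge|p-p'|$. If $p,p'\in\cO_5$, the same holds for $Y^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider the $(z_1,z_2)$ block. The term $\Psi_2$ contributes a matrix with eigenvalues $\pm a_2$. The other terms contribute at most $2\|D_\xi^2\Psi_1\|_\infty+3/100$. Part (b) follows likewise from the $(y_{n+1},y_{n+2})$ block. The particular cases correspond to $p'\notin\operatorname{supp}\Psi$.

In (c), the contribution of $\Psi_4$ has $\iota\ge2|p-p'|$ by \eqref{labels}. The contributions of $\Psi_3$ and $\Psi_5$ to the $Y^+$ block have Lipschitz constants at most $1/100$. For the $Y^-$ block, use in addition that $D_\xi^2\Psi_5$ is constant in $\cO_5$.
\end{proof}

\section{Estimates for pairs of Hessians}\label{S:cell}

From now on $\delta>0$ is sufficiently small. In this section, constants $C$ depend only on the objects chosen before $\epsilon$. Constants $C',c'$ may depend on all of $\Psi$, but not on $\delta$.

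\subsection{The cell function}
Set
\[
R=r_5/8,\qquad C_0=1+\|D_x^2\Psi\|_{C^1},\qquad G=8C_0/R,\qquad \rho=R\delta,\qquad\mu=G\delta .
\]
The functions that will be reproduced at each scale are
\[
\Pi_t(x):=R^{-2}\Psi(t,Rx),\qquad |t|\le3R .
\]
By \eqref{affine} we have $\Pi_t=\Pi_0+\frac12Q(t)[x]$ on $\overline B_1$, and $D^2\Pi_t(x)=H(t,Rx)$.

Let $p(x)=(x,x/\delta)\in\mathcal X$, and consider $\delta^2\Psi(p(x))+\mu\Pi_0(x)$. Let $a\in2\pi\delta\mathbb Z^d$ with $|a|\le2R$, and let $x=a+\delta\eta$ with $|\eta|\le R$. By \eqref{affine} and Taylor's formula, this function then equals $\delta^2\Psi(a,\eta)+\delta^3\Theta(x,\eta)$ plus an affine function of $x$, where
\[
\Theta(x,\eta)=\tfrac12Q(\eta)[\eta]+G\int_0^1(1-s)\,D^2\Pi_0\big(x-(1-s)\delta\eta\big)[\eta]\,ds .
\]
All derivatives of $\Theta$ are bounded on $\cO_5$ uniformly in $\delta$. To remove this remainder, fix $\omega\in C_c^\infty(\cO_5)$ with $\omega=1$ on $\{|p|\le4R\}$, and define
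\begin{equation}\label{V}
V(x)=\delta^2\Psi(p(x))+\mu\Pi_0(x)-\delta^3(\omega\Theta)(p(x)),\qquad V_t=V+\tfrac\mu2Q(t)[x].
\end{equation}
Let $|t|\le1/G$, so that $|\mu t|\le\delta$. For every $a\in2\pi\delta\mathbb Z^d$ with $|a|\le2R$ we obtain
\begin{align}
V_t(x)&=\mu\,\Pi_t(x)&&\text{for }\tfrac12\le|x|\le1,\label{outer}\\
V_t(x)&=\rho^2\,\Pi_{a+\mu t}\Big(\frac{x-a}\rho\Big)+\text{affine}&&\text{for }|x-a|\le\rho.\label{inner}
\end{align}
Moreover,
\begin{equation}\label{expand}
D^2V(x)=(H+\delta\,\mathcal G_\delta)(p(x)),\qquad\|\mathcal G_\delta\|_{C^1(\mathcal X)}\le C' .
\end{equation}
The following estimate is the core of the paper.

\begin{proposition}[indefinite differences]\label{P:cell}
For all $x,x'\in\overline B_1$ and $|\tau|\le2\delta$,
\begin{equation}\label{key}
\iota\big(D^2V(x)-D^2V(x')+Q(\tau)\big)\ge c'\delta\,\big(|x-x'|+|\tau|\big).
\end{equation}
\end{proposition}

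\subsection{Proof of Proposition \ref{P:cell}}
Let $M$ be the matrix in \eqref{key}. Write $p=p(x)=(x,z,y)$ and $p'=p(x')=(x',z',y')$, and set
\[
v_j=e^{iy_j}-e^{iy_j'},\qquad X=|z-z'|+|x-x'+\tau|,\qquad \Gamma=|\zeta-\zeta'| .
\]
We note that
\begin{equation}\label{triv}
|y-y'|\le2|v|,\qquad\delta|v|\le|x-x'|\le\Gamma\le X+|\tau| .
\end{equation}

\smallskip
\textbf{Case 1.} \emph{For one of the two signs, $\Psi$ is independent of $y^\pm$ and $\omega=0$ near both $p$ and $p'$.} In the block $Y^\pm$ of that sign, \eqref{V} and \eqref{affine} give
\[
M_{Y^\pm}=\mu\big(H(\tau/\mu,Rx)-H(0,Rx')\big)_{Y^\pm}+\delta^2\big(D_x^2\Psi(p)-D_x^2\Psi(p')\big)_{Y^\pm}.
\]
Here $|\tau/\mu|\le2/G\le R$, so both arguments of $H$ lie in $\cO_5$. Since $|p-p'|\le2|x-x'|/\delta$, Lemma \ref{L:profile}(c) yields
\[
\iota(M)\ge\max\{|\tau|,\,8C_0\delta|x-x'|\}-2C_0\delta|x-x'| ,
\]
which implies \eqref{key}.

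Case 1 applies whenever neither point lies in $\cO_2$. By symmetry, we assume from now on that $p\in\cO_2$.

\smallskip
\textbf{Case 2.} $\Gamma\ge r_3$. If $p'\notin\cO_1$, then $\iota(H(p)-H(p'))\ge2$ by Lemma \ref{L:profile}(a). If $p'\in\cO_1$, we use the block $W$. By \eqref{labels}, \eqref{Psi2} and \eqref{eps}--\eqref{Psi5},
\[
\iota(H(p)-H(p'))\ge\tfrac{99}{100}\Gamma-\tfrac6{100}r_3 .
\]
In both situations \eqref{expand} gives $\iota(M)\ge r_3/2$, and \eqref{key} follows.

\smallskip
\textbf{Case 3.} \emph{$\Gamma<r_3$, and one of $p,p'$ lies in $\cO_3$.} Then $|\zeta|,|\zeta'|\le2r_3$. By \eqref{Psi2}, \eqref{r3a}, \eqref{eps}--\eqref{Psi5} and \eqref{expand},
\begin{equation}\label{case3}
\big|M_W-\cL(z-z',x-x'+\tau,\epsilon v)\big|\le\tfrac\epsilon4|v|+\tfrac2{100}\Gamma+\big(\tfrac{2\epsilon}{100}+C'\delta\big)|p-p'| .
\end{equation}
We must control a possible cancellation between $x-x'$ and $\tau$. If $|x-x'|\ge3\delta$, then $|x-x'|\le3|x-x'+\tau|$. Otherwise $|x-x'|/\delta<\pi$ is less than half a period, so $|x-x'|\le\delta(|z-z'|+|y-y'|)$. In either event
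\[
\Gamma\le3X+2\delta|v|,\qquad|p-p'|\le3X+4|v| .
\]
The right-hand side of \eqref{case3} is thus at most $\frac12(X+\epsilon|v|)$. By \eqref{labels} we get $\iota(M)\ge\frac12(X+\epsilon|v|)$. This proves \eqref{key}, because $|x-x'|+|\tau|\le X+2\Gamma$.

\smallskip
\textbf{Case 4.} \emph{$\Gamma<r_3$, and neither point lies in $\cO_3$.} Now $p,p'\in\cO_1$, and $\Psi_4$, $\Psi_5$, $\omega$ vanish near both points. If $|g(z)|>2$, then by \eqref{r3b} one of $\ell^\pm$ is negative at both $z$ and $z'$, and Case 1 applies. We therefore assume $|g(z)|\le2$. In this case we test $M$ against a suitable positive semidefinite matrix.

\smallskip
\emph{Step 1: decomposition of $M$.} We call a sign $\pm$, and the indices $j\in I^\pm$, \emph{active} if
\[
\ell^\pm:=\ell^\pm(z)>\max\{\Gamma,\delta^{1/8}\}.
\]
Let $M^0=H^0(\zeta)-H^0(\zeta')+Q(\tau)_W$, which vanishes outside the block $Z$. Define $\cE$ by
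\begin{equation}\label{decomp}
M=M^0+Q(\tau)_Y+\epsilon\sum_{j\text{ active}}\re\big(v_jH_j(\zeta)\big)+\cE .
\end{equation}
We claim that
\begin{equation}\label{err}
|\cE|\le(C\epsilon+C'\delta)\Gamma,\qquad|\cE_{Y^\pm}|\le\big(C\epsilon(\ell^\pm)^4+C'\delta\big)\Gamma\quad\text{if $\pm$ is active}.
\end{equation}

The terms $\Psi_1+\Psi_2$ and $\mu\Pi_0$ contribute to $D^2V$ the matrix $H^0(\zeta)$, plus $\delta$ times a uniformly Lipschitz function of $\zeta$. They thus contribute at most $C'\delta\Gamma$ to $\cE$.

The term $\Psi_3$ contributes $\epsilon\sum_j\re(K_j(\zeta)e^{iy_j})$ to $D^2V$, where $K_j=H_j+\delta J_j$. The entries of $H_j$ and $J_j$ are combinations, with bounded coefficients, of derivatives of $\alpha_j$ of order at most two. For $j\in I^\pm$, the block of $H_j$ on the other space $Y^\mp$ is zero, and that of $J_j$ is $\delta(D_x^2\alpha_j)_{Y^\mp}$. The index $j\in I^\pm$ contributes to $\cE$ the matrix
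\[
\epsilon\re\Big(\delta v_jJ_j(\zeta)+e^{iy_j'}\big(K_j(\zeta)-K_j(\zeta')\big)\Big).
\]
By \eqref{flat} and \eqref{triv}, its norm is at most $C\epsilon(\max\{\ell^\pm,0\}+\Gamma)^8\,\Gamma$. This is at most $C\epsilon\Gamma$ always, and at most $C\epsilon(\ell^\pm)^4\Gamma$ if $j$ is active. Its block on $Y^\mp$ has norm at most $C\delta\Gamma$.

An inactive index $j\in I^\pm$ contributes also $\epsilon\re(v_jH_j(\zeta))$. This matrix vanishes on $Y^\mp$, and its norm is at most $C\epsilon\max\{\Gamma^8,\delta\}|v|\le C\epsilon\Gamma$. This proves \eqref{err}.

\smallskip
\emph{Step 2: the test matrix.} By \eqref{labels} and \eqref{Psi2}, $\iota(M^0_W)\ge X-\Gamma/100$. Choose a unit vector $e^0\in W$ with $M^0[e^0]\ge X-\Gamma/100$. Let $\nu=\nabla g(z)/|\nabla g(z)|$, and let $e=e^0\pm\kappa\nu$, with the sign for which $|e\cdot\nu|\ge\kappa$. By \eqref{kappa} and \eqref{triv},
\begin{equation}\label{M0}
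M^0[e]\ge M^0[e^0]-3\kappa|M^0|\ge X-\tfrac17(X+|\tau|).
\end{equation}
For active $j$, take $b_j,k_j$ from Lemma \ref{L:shell} (equation on the shell). For the other $j$, put $b_j=0$ and $k_j=k_0$. With $b=\sum_jb_j\be_j$, define
\[
A=(e+b)\otimes(e+b)+\sum_jk_j\,\be_j\otimes\be_j+k_0\frac{Q(\tau)_Y}{|Q(\tau)_Y|},
\]
omitting the last term if $\tau=0$. Since $k_j\ge k_0$, we have $A\ge0$. Also $\operatorname{tr}A\le C\delta^{-1/2}$.

\smallskip
\emph{Step 3: testing.} We evaluate $A$ on the four terms of \eqref{decomp}. First, $A:M^0=M^0[e]$. Second, $Q(\tau)_Y$ has zero diagonal and $|b|^2+1\le k_0$, so
\[
A:Q(\tau)_Y\ge(k_0-|b|^2)\,|Q(\tau)_Y|\ge|\tau| .
\]
Third, $H_j\be_{j'}=0$ for $j'\ne j$, so $(H_j)_Y$ is diagonal. For active $j$, Lemma \ref{L:shell} gives
\[
A:H_j(\zeta)=H_j(\zeta)[e+b_j\be_j]+k_jH_j(\zeta)[\be_j]=0 .
\]
Finally, the only entries of $A$ which are not bounded by $C$ come from $k_j\le C(\ell^\pm)^{-4}$ with $j$ active. Hence \eqref{err} gives
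\begin{equation}\label{AE}
|A:\cE|\le\big(C_*\epsilon+C'\delta^{1/2}\big)\Gamma ,
\end{equation}
where $C_*$ depends only on the objects chosen before $\epsilon$.

Combining these four estimates with \eqref{M0}, \eqref{eps} and \eqref{triv}, we get $A:M\ge\frac12(X+|\tau|)$. Therefore
\[
\lambda_{\max}(M)\ge c'\delta^{1/2}(X+|\tau|)\ge\tfrac12c'\delta^{1/2}\big(|x-x'|+|\tau|\big).
\]
Steps 2 and 3 apply equally to $-M$, with $-M^0$ and $-Q(\tau)_Y$ in place of $M^0$ and $Q(\tau)_Y$. This proves \eqref{key}. \qed

\subsection{Consecutive generations}
We shall iterate in the balls $B_\rho(a)$, $a\in\cJ$, and use parameters $t\in\cT$, where
\[
\cJ=\Big\{a\in2\pi\delta\mathbb Z^d:|a|\le\frac1{2G}\Big\},\qquad\cT=\bigcup_{a\in\cJ}\overline B_\delta(a),\qquad\cD=\overline B_1\setminus\bigcup_{a\in\cJ}B_\rho(a).
\]
Since $\cT\subset B_{1/G}$, we have $a+\mu t\in\cT$ for $a\in\cJ$ and $t\in\cT$. Define the compact sets
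\[
S=\{D^2V_t(x):x\in\cD,\ t\in\cT\}\ \subset\ \tilde S=\{D^2V(x)+Q(\tau):|x|\le1,\ |\tau|\le\delta\}.
\]

\begin{lemma}[consecutive generations]\label{L:gen}
Let $M'=D^2V_{t'}(x')$ with $|x'|\le1$ and $t'\in\cT$.
\begin{enumerate}
\item[(a)] $\iota(M')\ge\mu$ and $|M'|\le C'$.
\item[(b)] If $|x'|\ge1/2$, then $\mu^{-1}M'\in\tilde S$.
\item[(c)] If $|x'|<1/2$, then $\iota(M-\mu^{-1}M')\ge\delta$ for all $M\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar p=(t',Rx')\in\cO_5$. If $p(x')\in\cO_2$, then Lemma \ref{L:profile}(a) and \eqref{expand} give
\begin{equation}\label{alt1}
\iota(M')\ge1 .
\end{equation}
Otherwise $\Psi$ is independent of $y$ and $\omega=0$ near $p(x')$, so that
\begin{equation}\label{alt2}
|\mu^{-1}M'_Y-H(\bar p)_Y|\le C_0\delta^2/\mu\le\delta .
\end{equation}
In the latter case Lemma \ref{L:profile}(b) gives $\iota(M')\ge(2-\delta)\mu$. Together with \eqref{expand}, this proves (a).

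For (b), choose $a\in\cJ$ with $|t'-a|\le\delta$. By \eqref{outer} and \eqref{inner},
\[
\mu^{-1}M'=D^2\Pi_{t'}(x')=D^2V(a+\rho x')+Q(t'-a).
\]

For (c), let $M=D^2V_t(x)$ with $x\in\cD$ and $t\in\cT$. If \eqref{alt1} holds, then $\iota(M-\mu^{-1}M')\ge\mu^{-1}-C'\ge1$. So assume \eqref{alt2}, and note that $|\bar p|\le3R/4$.

If $|p(x)|\ge R$, then Lemma \ref{L:profile}(b),(c) give $\iota(H(p(x))_Y-H(\bar p)_Y)\ge R/4$. Hence $\iota(M-\mu^{-1}M')\ge R/4-C'\delta\ge R/8$.

If $|p(x)|<R$, then $x\in B_\rho(a)$ for some $a\in2\pi\delta\mathbb Z^d$ with $|a|\le2R$. By \eqref{inner},
\[
M=H\big(a+\mu t,(x-a)/\delta\big).
\]
Since $x\in\cD$, we have $a\notin\cJ$, and so $|a+\mu t-t'|\ge(2\pi-2)\delta\ge4\delta$. Lemma \ref{L:profile}(c) and \eqref{alt2} now give $\iota(M-\mu^{-1}M')\ge3\delta$.
\end{proof}

\section{Limits on regularity and convergence rates}\label{S:rates}

\subsection{The operator and the solution}
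The constants $R$ and $G$ do not depend on $\delta$. We have $\rho/\mu=R/G<1$ and $\rho^d\,\#\cJ\ge c(d)(R/G)^d$. Given $\sigma$, we may therefore fix $\delta$ so small that
\begin{equation}\label{delta}
\rho/\mu\ge\rho^\sigma,\qquad\rho^d\,\#\cJ\ge\rho^\sigma,\qquad 4C'\mu\le1,
\end{equation}
with $C'$ from Lemma \ref{L:gen}(a). Constants may now depend on $\delta$.

To obtain \eqref{rough} in every direction, we make one last change to $V$. Fix $x^\circ$ with $|x^\circ|=1/4$. By Borel's lemma there is a smooth function, vanishing to fourth order at $x^\circ$, with arbitrarily prescribed Taylor coefficients of orders $4$ and higher. A cutoff at a small radius makes its $C^3$ norm as small as we like. We add such a function, supported in $B_{1/8}(x^\circ)$, to $V$. We choose it so that the Taylor term of degree $l$ of $V$ at $x^\circ$ becomes $|x-x^\circ|^l$ for every even $l\ge4$. Then there are radii $0<\varrho_l<1/8$ such that
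\begin{equation}\label{borel}
\partial_e^lV\ge1\quad\text{in }B_{\varrho_l}(x^\circ)\subset\cD,\qquad|e|=1 .
\end{equation}
This change does not affect \eqref{outer}, \eqref{inner} or Lemma \ref{L:gen}(b). If it is small enough in $C^3$, then \eqref{key} persists with $c'/2$. Lemma \ref{L:gen}(a),(c) persist with $2C'$ in place of $C'$, since their lower bounds were proved with room to spare. We keep the notation $V$, $S$, $\tilde S$.

\begin{lemma}[existence of $F$]\label{L:F}
The set $S$ satisfies the assumptions of Proposition \ref{P:operator}.
\end{lemma}

\begin{proof}
By Lemma \ref{L:gen}(a), $0\notin S$. Since $D^2V$ is Lipschitz, \eqref{key} gives
\[
\iota(M-M')\ge c|M-M'|\qquad\text{for }M,M'\in\tilde S .
\]
For assumption (i) it suffices, by scaling, to consider $M-\mu^{-k}M'$ with $M,M'\in S$ and $k\ge0$. The case $k=0$ has just been settled. The case $k=1$ follows from Lemma \ref{L:gen}(b),(c). For $k\ge2$, Lemma \ref{L:gen}(a) and \eqref{delta} give
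\[
\iota(M-\mu^{-k}M')\ge\mu^{1-k}-2C'\ge\tfrac12\mu^{1-k},\qquad|M-\mu^{-k}M'|\le4C'\mu^{-k}.
\]

For assumption (ii), we may assume by scaling that $M_0\in S$ and $M_0\notin\mu^kS$ for all $k\ge1$. Near $M_0$, the set $\Sigma$ then lies in $S\cup\mu^{-1}S$, and hence in $\tilde S$ by Lemma \ref{L:gen}(b),(c). By \eqref{key}, the smooth map $(x,\tau)\mapsto D^2V(x)+Q(\tau)$ is injective on $\overline B_1\times\overline B_\delta$. Passing to difference quotients in \eqref{key}, we see that its differential sends nonzero vectors to matrices with $\iota>0$. This proves (ii).
\end{proof}

Let $F$ be the operator given by Proposition \ref{P:operator}. By \eqref{outer}, the function $\varphi=V-\mu\Pi_0$ is supported in $\overline B_{1/2}$, and $\varphi=V_t-\mu\Pi_t$ on $\overline B_1$ for all $t\in\cT$. Put
\[
\cJ_0=\{0\},\qquad\cJ_{k+1}=\cJ_k+\rho^k\cJ .
\]
For each $k$ the balls $B_{\rho^k}(a)$, $a\in\cJ_k$, are disjoint. Define
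\begin{equation}\label{u}
u_k(x)=\mu\Pi_0(x)+\sum_{j=0}^k\Big(\frac{\rho^2}\mu\Big)^j\sum_{a\in\cJ_j}\varphi\Big(\frac{x-a}{\rho^j}\Big),\qquad u=\lim_{k\to\infty}u_k .
\end{equation}
Since $\rho/\mu<1$, the limit exists in $C^1(\overline B_1)$. It is smooth outside the compact set
\[
\mathcal C=\bigcap_k\bigcup_{a\in\cJ_k}\overline B_{\rho^k}(a),
\]
which has measure zero because $\rho^d\,\#\cJ<1$. Induction on $k$, using \eqref{inner}, shows that for each $a\in\cJ_k$ there is $t\in\cT$ with
\begin{equation}\label{selfsim}
u_k(x)=\Big(\frac{\rho^2}\mu\Big)^kV_t\Big(\frac{x-a}{\rho^k}\Big)+\text{affine}\qquad\text{on }\overline B_{\rho^k}(a).
\end{equation}
All later terms in \eqref{u} vanish near $a+\rho^k\cD$.

\begin{lemma}[viscosity solution]\label{L:visc}
The function $u$ is a viscosity solution of \eqref{pde}.
\end{lemma}

\begin{proof}
Let $x\in B_1$. If $x\in a+\rho^j\cD$ for some $j\le k$ and $a\in\cJ_j$, then $D^2u_k(x)\in\mu^{-j}S$, and so $F(D^2u_k(x))=0$. Otherwise $x\in B_{\rho^k}(a)$ for some $a\in\cJ_k$, and $\iota(D^2u_k(x))\ge\mu^{1-k}$ by Lemma \ref{L:gen}(a).

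Suppose that $\psi\in C^2$ and that $u-\psi$ has a strict local maximum at $x_0$. Then $u_k-\psi$ has local maxima at points $x_k\to x_0$, where $D^2u_k(x_k)\le D^2\psi(x_k)$. The right-hand side is bounded, so the second alternative is impossible for large $k$. Hence
\[
F(D^2\psi(x_k))\ge F(D^2u_k(x_k))=0,
\]
and $F(D^2\psi(x_0))\ge0$ in the limit. Minima are treated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
It remains to prove \eqref{rough}. Fix an even $l\ge4$, and let $h_0=\varrho_l/(2l)$. For $0<h\le h_0$ choose $k\ge0$ with $\rho^{k+1}<h/h_0\le\rho^k$, and set
\[
E_h=\bigcup_{a\in\cJ_k}B_{\rho^k\varrho_l/2}(a+\rho^kx^\circ)\subset B_{1/2}.
\]
By \eqref{delta},
\[
|E_h|=c\,(\rho^d\,\#\cJ)^k\ge c\,\rho^{k\sigma}\ge c\,h^\sigma .
\]
For $x\in E_h$ and $|e|=1$, the segment $[x,x+lhe]$ lies in a ball $a+\rho^kB_{\varrho_l}(x^\circ)$, on which $u=u_k$. Therefore \eqref{selfsim}, \eqref{borel} and \eqref{delta} give
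\[
\Delta_{he}^lu(x)\ge\Big(\frac h{\rho^k}\Big)^l\Big(\frac{\rho^2}\mu\Big)^k\ge c\,\rho^{k(1+\sigma)}\ge c\,h^{1+\sigma}.
\]
This is \eqref{rough}. It implies $\|\Delta^l_{he}u\|_{L^p(B_{1/2})}\ge c\,h^{1+\sigma+\sigma/p}$. A function which is locally in $B^{1+s}_{p,\infty}$ has $\|\Delta^l_{he}u\|_{L^p(B_{1/2})}=O(h^{1+s})$ for $l>1+s$, and $W^{1+s,1}\subset B^{1+s}_{1,\infty}$. The last assertions follow. \qed

\begin{remark}[partial regularity]
The self-similar set $\mathcal C$ has Hausdorff dimension $\ln\#\cJ/\ln(1/\rho)\ge d-\sigma$. On the sets $a+\rho^k\cD$, $a\in\cJ_k$, we have $|D^2u|\ge\mu^{1-k}\ge\mu\rho^{-k(1-\sigma)}$, and their total measure is at least $c\rho^{k\sigma}$. Thus $\mathcal C$ is the singular set of $u$, and $D^2u\notin L^p$ for $p\ge\sigma/(1-\sigma)$. The exponents in \cite{Lin,ASS} must therefore depend on $\Lambda/\lambda$, even for solutions of \eqref{pde} with smooth $F$.
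\end{remark}

\subsection{Proof of Theorem \ref{T:barrier}}
Fix an even $l>\max\{k,3\}$. For a cell $T$, choose $a_T,a_T'\in\overline T$ at distance $\operatorname{diam}T$, and set
\[
e_T=\frac{a_T'-a_T}{\operatorname{diam}T},\qquad\theta_T=\frac{lh}{\operatorname{diam}T}.
\]
Let $T'=(1-\theta_T)T+\theta_Ta_T$ if $\theta_T<1$, and $T'=\emptyset$ otherwise. By convexity, $[x,x+lhe_T]\subset T$ for all $x\in T'$. Moreover $|T\setminus T'|\le d\,\theta_T|T|\le Ch|T|^{1-1/d}$. H\"older's inequality gives
\[
\sum_T|T\setminus T'|\le ChN^{1/d}.
\]
We choose $h=c_0N^{-1/(d(1-\sigma))}$, with $c_0\le h_0$ so small that this sum is at most $|E_h|/2$. Since $\Delta^l_{he_T}v_N=0$ on $T'$, estimate \eqref{rough} yields
\[
c\,h^{1+2\sigma}\le\sum_T\int_{T'}\big|\Delta^l_{he_T}(u-v_N)\big| .
\]
Each integral is at most $2^l\|u-v_N\|_{L^1(T)}$, and also at most $2^{l-1}h\|\nabla(u-v_N)\|_{L^1(T)}$. Both assertions follow, because $(1+2\sigma)/(1-\sigma)\le1+s$ and $2\sigma/(1-\sigma)\le s$. \qed

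\begin{remark}[scope of the barrier]
Theorem \ref{T:barrier} concerns best approximation. It applies to every method whose output is a piecewise polynomial of bounded degree on convex cells, monotone or not, and to every $L^p$ norm with $p\ge1$. It does not assert that some scheme attains order one, and it does not cover trial functions built from local solutions of the equation.
\end{remark}

\end{document}
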